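# Global fluctuations for 2D log-gas dynamics. Gaussian limit and covariance kernel

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article concerns the Langevin dynamics of $N$ charges in dimension two,
$$d\lambda^i_t=\frac{1}{\sqrt N}\,dW^i_t-\nabla V(\lambda^i_t)\,dt-\frac{\beta}{2N}\sum_{j\ne i}\nabla g(\lambda^i_t-\lambda^j_t)\,dt,$$
where $g$ is the logarithmic Coulomb kernel and $\beta>0$ is fixed. On the line, the fluctuations around the mean-field limit are known to be Gaussian. We prove the two-dimensional counterpart, at every temperature and out of equilibrium, for smooth densities on the torus or in the plane. Centered linear statistics converge, without normalization, to a Gaussian process whose covariance we compute. Unlike in dimension one, the mean is not determined by macroscopic data, and the short-distance covariance solves an upper-convected Maxwell equation.

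**Keywords:** Coulomb gas, Dyson's Brownian motion, fluctuations, modulated energy, nonlinear filtering, first-passage percolation

**Mathematics Subject Classification:** 60F05; 60K35; 60B20; 82C22

## 1. Introduction and statement of main results

### 1.1 Introduction

Fix $\beta>0$, a torus $\mathbb T=\mathbb R^2/a\mathbb Z^2$ and $V\in C^\infty(\mathbb T)$. Let $g$ be even and smooth away from $0$, with $g+\log|\cdot|$ smooth near $0$. The main example is the Green function, $-\Delta g=2\pi(\delta_0-a^{-2})$. We study the system
$$d\lambda^i_t=\frac{1}{\sqrt N}\,dW^i_t-\nabla V(\lambda^i_t)\,dt-\frac{\beta}{2N}\sum_{j\ne i}\nabla g(\lambda^i_t-\lambda^j_t)\,dt,\qquad i=1,\dots,N,\tag{1.1}$$
where the $W^i$ are independent planar Brownian motions. It is reversible for the Coulomb gas
$$Z_N^{-1}\exp\Big(-\beta\sum_{i<j}g(\lambda^i-\lambda^j)-2N\sum_iV(\lambda^i)\Big)\,d\lambda^1\cdots d\lambda^N.\tag{1.2}$$
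The value $\beta=2$ corresponds to the Ginibre ensemble. The mean-field equation is
$$\partial_t\rho_t+\operatorname{div}(\rho_tu_t)=0,\qquad u_t=-\nabla V-\tfrac\beta2\nabla g*\rho_t.\tag{1.3}$$
Since $-\operatorname{div}u\le C$, the density stays bounded on bounded time intervals. The classical argument for the planar Euler equation [MB, Ch. 4] then gives a global smooth solution for every smooth probability density $\rho_0\ge0$. We write $\Psi_{\sigma,t}$ for the flow of $u$ from time $\sigma$ to time $t$.

The fluctuation process is $Y^N_t=\sum_i\delta_{\lambda^i_t}-N\rho_t$. Itô's formula reads
$$dY^N_t(f_t)=Y^N_t\big((\partial_t+\mathcal L_t)f_t\big)dt+\Big(\frac1{2N}\sum_i\Delta f_t(\lambda^i_t)-A_t(f_t)\Big)dt+\frac1{\sqrt N}\sum_i\nabla f_t(\lambda^i_t)\cdot dW^i_t,\tag{1.4}$$
where $\mathcal L_tf=u_t\cdot\nabla f+\frac\beta2\,g*\operatorname{div}(\rho_t\nabla f)$, and $A_t$ is the *stress*
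$$A_t(f)=\frac\beta{4N}\iint_{\lambda\ne\lambda'}\big(\nabla f(\lambda)-\nabla f(\lambda')\big)\cdot\nabla g(\lambda-\lambda')\,dY^N_t(\lambda)\,dY^N_t(\lambda').$$

We first recall what is known. On the line, (1.1) is Dyson's Brownian motion [Dy]. Gaussian fluctuations were obtained at equilibrium by Spohn [Sp], and for harmonic potentials by Israelsson [Is] and Bender [Be]. Unterberger treated convex potentials in [U1] and studied the covariance kernel in [U2], which is the starting point of this work. Huang and Landon [HL] reached mesoscopic scales.

In dimension two, the central limit theorem for the *static* gas is due to [RV, AHM] for $\beta=2$, and to Leblé and Serfaty [LS] and Bauerschmidt, Bourgade, Nikula and Yau [BBNY] for all $\beta$. Bolley, Chafaï and Fontbona [BCF] proved that the planar dynamics is well posed. Laws of large numbers follow from the modulated energy method [Du, Se, BJW].

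Dynamical central limit theorems for singular kernels are known when the noise is of order one, that is for $\beta\asymp1/N$ [WZZ, DGR]. The fluctuations then have size $\sqrt N$. Bourgade, Cipolloni and Huang [BCH] treat the eigenvalues of the non-Hermitian Ornstein–Uhlenbeck process, which do not solve (1.1). To our knowledge, no central limit theorem for (1.1) out of equilibrium was available for any fixed $\beta$.

The obstacle is the stress. On the line its kernel is smooth and $A_t=O(1/N)$. In dimension two the kernel is discontinuous on the diagonal, and $A_t$ is a microscopic observable of order one, as large as the fluctuations themselves. The static proofs evaluate it through partition functions, which are not available here. Moreover, a particle needs a time of order one to diffuse across the interparticle distance, so one cannot appeal to local equilibrium. Finally, the Hamiltonian is not convex, and the gas is expected to crystallize for large $\beta$.

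### 1.2 Main results

As in dimension one, the initial configuration must be close to $N\rho_0$. We express this in the *microscopic coordinates* $x=\sqrt N\lambda$, in which the torus has side $L=a\sqrt N$.

A *scale* is a number $r=2^{-j}L\ge1$ with $j\ge0$ an integer. Let $\mathcal D_r$ be the dyadic partition into squares of side $r$. The squares of the smallest scale are called *unit squares*. For $Q\in\mathcal D_r$, let $Q^*$ be the concentric square of side $3r$, or the whole torus if $3r>L$. Let $\mathcal T_j(Q)$ be the set of $C^j$ functions supported in $Q^*$ with $|\nabla^if|\le r^{-i}$ for $0\le i\le j$. For a signed measure $\nu$, put
$$[\nu]_{Q,j}=\sup_{f\in\mathcal T_j(Q)}|\nu(f)|,\qquad[\nu]_Q=[\nu]_{Q,2}.$$
Let $\ell$ be the scale with $N^{1/2000}\le\ell<2N^{1/2000}$.

**Assumptions.** *The initial points are deterministic and distinct. For some $K=K_N\ge1$ with $K=O((\log\log N)^2)$:*

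*(i) (local energy) for every $Q\in\mathcal D_\ell$, with $P$ ranging over dyadic squares,*
$$\sum_{P\subset Q}[Y^N_0]_P^2+\sum_{x_i\in Q}\sum_{j\ne i}\log_+\frac1{|x_i-x_j|}\le K\ell^2;$$

*(ii) (weak rigidity) $[Y^N_0]_Q\le Kr^{1/2}$ for all $Q\in\mathcal D_r$, $r\ge\ell$.*

We call such data *admissible*. They exist for every smooth $\rho_0$. A sample of the Coulomb gas with equilibrium density $\rho_0$ is admissible with probability tending to one (Proposition 5.1). So the results apply, conditionally on the initial configuration, to a gas in equilibrium whose potential is switched at time $0$.

**(A)** The main result is the central limit theorem. Let $\sigma\mapsto S_{\sigma,t}f$ solve $(\partial_\sigma+\mathcal L_\sigma)f_\sigma=0$ with $f_t=f$. The operator $\mathcal L_\sigma-u_\sigma\cdot\nabla$ is bounded on each $C^j$, see (2.9) below, and hence so is $S_{\sigma,t}$.

**Theorem 1.1.** *Let $\beta>0$ and $T<\infty$, and let the initial data be admissible. Then $Y^N-\mathbb EY^N$ converges in law in $C([0,T],H^{-12}(\mathbb T))$ to the centered Gaussian process $Y^\infty$ with*
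$$\operatorname{Cov}\big(Y^\infty_t(f),Y^\infty_{t'}(f')\big)=\int_0^{t\wedge t'}\!\!\int_{\mathbb T}\rho_\sigma\,\nabla S_{\sigma,t}f\cdot\nabla S_{\sigma,t'}f'\;d\lambda\,d\sigma.\tag{1.5}$$
*All joint moments of centered smooth linear statistics converge. Moreover $|\mathbb EY^N_t(f)-Y^N_0(S_{0,t}f)|\le C_fK$ for smooth $f$.*

**Corollary 1.2 (the plane).** *The same holds on $\mathbb R^2$, with $g=-\log|\cdot|$ and compactly supported test functions, under the following conditions. The potential is smooth with $\lambda\cdot\nabla V(\lambda)\ge-C(1+|\lambda|^2)$, and $\rho_0\in C_c^\infty$. The initial points lie in a fixed disc and are admissible for the planar dyadic squares of sides $2^j\sqrt N\ge1$, $j\in\mathbb Z$.*

Densities with a jump at the edge, such as the circular law, are not covered.

**(B)** The second group of results describes the limit. At equilibrium it is an Ornstein–Uhlenbeck process which relaxes to the Laplacian of a Gaussian free field. Out of equilibrium its short-distance covariance is anisotropic and depends on the history of the flow (Theorem 4.1). On the line, the limiting mean solves a closed equation [U2, §3.3]. Proposition 4.2 shows that no such equation exists here, so the centering in Theorem 1.1 cannot be replaced by a function of macroscopic data.

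The proof shows that the stress is asymptotically deterministic, without computing it. Section 2 propagates the Assumptions in time, using a localized modulated energy and commutator estimates of the kind found in [LS, Se, RS]. Its static analogue is the local law of [AS].

Section 3 shows that observing the particles in a typical mesoscopic disc gives almost no information on any prescribed bounded random variable. Spatial averages of local observables must then concentrate. The idea of solving a hierarchy of inequalities indexed by sets of particles through a percolation process comes from Lacker, Yeung and Zhou [LYZ], who apply it to relative entropies. Here the hierarchy comes from nonlinear filtering, and the percolation acts on all scales at once.

## 2. The particle system at mesoscopic scales

### 2.1 General framework

In Sections 2, 3, 4.3 and 5 we use microscopic coordinates, and write $Y=Y^N$ and $x_{ij}=x_i-x_j$. Put $G(x)=\frac\beta2g(x/\sqrt N)$ and $\mu_t(x)=\rho_t(x/\sqrt N)$. We keep the letters $u,\Psi$ for the rescaled velocity and flow. For $j\ge1$ we have $|\nabla^j\mu|\le CL^{-j}$ and $|\nabla^ju|+|\nabla^j\Psi_{\sigma,t}|\le CL^{1-j}$. The system and the stress become
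$$dx_i=dW^i+\Big(u(x_i)+\nabla G*\mu(x_i)-\sum_{j\ne i}\nabla G(x_{ij})\Big)dt,$$
$$A(f)=\frac12\iint_{x\ne y}(\nabla f(x)-\nabla f(y))\cdot\nabla G(x-y)\,dY\,dY.$$

*Notation.* Throughout, $N$ is large. Constants $c,C$ may depend on $a,\beta,g,V,\rho_0,T$ and on the order of a moment or derivative, but not on $N$ or $K$. An event is *overwhelming* if its complement has probability $O(N^{-p})$ for every $p$. We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb P)$. A function has *size $M$ at scale $r$* if its derivatives of order $j$ are $O(Mr^{-j})$ for the orders under consideration. The number of particles in $P\in\mathcal D_s$ is $n_P$, so that $n_P\le Cs^2+C[Y]_P$.

We decompose $G$ in the manner of Fefferman and de la Llave [FL]. Let $k=\chi*\chi$, where $\chi\ge0$ is smooth, radially nonincreasing, supported in $B(0,1/8)$, and normalized by $k(0)=\beta/2$. For $0<r\le L$ set
$$G_r(x)=\int_0^rk(x/s)\,\frac{ds}s=G_1(x/r).$$
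This function is nonnegative and supported in $B(0,r/4)$, and $G_r+\frac\beta2\log|\cdot|$ is smooth near $0$. For a scale $s<L$ put $k_s=G_s-G_{\max(s/2,1)}$, and put $k_L=G-G_{L/2}$. Then $G=G_1+\sum_sk_s$, and $k_s$ has size $1$ at scale $s$.

**Lemma 2.1.** *(i) Let $\kappa(x,y)$ be supported in $\{|x-y|\le s/4\}$, with no condition if $s=L$. Suppose that $|\nabla_x^i\nabla_y^{i'}\kappa|\le M_Ps^{-i-i'}$ on $P^*\times P^*$ for $i,i'\le j$ and $P\in\mathcal D_s$. Then*
$$\Big|\iint\kappa\,d\nu\,d\nu'\Big|\le C\sum_{P\in\mathcal D_s}M_P[\nu]_{P,j}[\nu']_{P,j}.$$

*(ii) For every scale $r$,*
$$\sum_{s\le r}\sum_{P\in\mathcal D_s}[\nu]_P^2\le C\iint(G_r-G_1)(x-y)\,d\nu\,d\nu+C\sum_{P\text{ unit}}|\nu|(P)^2.$$

*(iii) If $\nu$ is random and $Q\in\mathcal D_r$, then $\|[\nu]_{Q,6}\|_p\le C\sup\|\nu(f)\|_p$, the supremum being over $f\in\mathcal T_3(Q')$ and $Q'\in\mathcal D_{\min(r,L/2)}$.*

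**Proof.** (i) Take a partition of unity in $x$ at scale $s$. Integrate each piece first in $y$ and then in $x$.

(ii) Integration by parts gives $[\nu]_P\le Cs\|(1-s^2\Delta)^{-1}\nu\|_{L^2(P^*)}$. So the left side is bounded by the quadratic form with Fourier multiplier $C\sum_{s\le r}s^2(1+s^2|\xi|^2)^{-2}$. This multiplier is at most $C\min(r,|\xi|^{-1})^2$ for $|\xi|\le1$, and at most $C|\xi|^{-4}$ otherwise.

The multiplier of $G_r-G_1$ is $\int_1^rs\,\hat k(s\xi)\,ds\ge0$. For $|\xi|\le1$ it is at least $c(\min(r,|\xi|^{-1})^2-1)$. What remains is bounded by $C(1+|\xi|^2)^{-2}$, whose kernel is bounded and decays exponentially. This gives the last term.

(iii) Expand $f\in\mathcal T_6(Q)$ in a Fourier series on a square of side $5r$ and multiply by a fixed cutoff. If $r\ge L/4$, expand on the torus instead. The $n$-th coefficient is $O((1+|n|)^{-6})$, and the $n$-th mode has $C^3$ size $(1+|n|)^3$ at scale $r$. Sum over $n\in\mathbb Z^2$. $\square$

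Let $\delta(t)$ be the minimal distance between particles, and put $\mathsf l(t)=\log(2+1/\delta(t))$.

**Lemma 2.2.** *The system has a global strong solution without collisions. The event $\int_0^T\mathsf l^2\,dt\le\ell^{1/2}/4$ is overwhelming.*

**Proof.** The function $H=\sum_{i<j}G(x_{ij})$ is at least $-CN^2$, blows up at collisions, and is initially at most $N^C$. Since $\Delta G$ is bounded off the origin,
$$dH\le(N^C-\tfrac12|\nabla H|^2)\,dt+\nabla H\cdot dW.$$
As in [BCF], localization excludes collisions and gives $\mathbb E\int_0^T|\nabla H|^2dt\le N^C$.

Suppose that $\delta\le1/N$. Join particles at distance at most $1/N$, and let $J$ be the component of the closest pair. It has diameter at most $1$, so we may view its points as complex numbers. Melnikov's identity [Me] says that the sum of $\big((z_1-z_2)\overline{(z_1-z_3)}\big)^{-1}$ over the six orderings of three points is their inverse squared circumradius. It is therefore nonnegative, and
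$$\sum_{i\in J}\Big|\sum_{j\in J\setminus i}\frac1{x_{ij}}\Big|^2\ge\sum_{i\ne j\in J}|x_{ij}|^{-2}.$$
All other contributions to $\nabla_iH$, $i\in J$, are $O(N^2)$. Hence $\delta^{-2}\le C|\nabla H|^2+CN^5$ in all cases, and $\mathbb E\int_0^Te^{2\mathsf l}dt\le N^C$. Conclude by Markov's inequality, using $\mathsf l^2\le\ell^{1/4}+Ce^{-\ell^{1/8}}e^{2\mathsf l}$. $\square$

### 2.2 Propagation of the local bounds

**Theorem 2.3.** *On an overwhelming event, the following holds for all $0\le t_0\le t\le T$, all $i$, all scales $\ell\le r<L$ and all discs $B$ of radius $r$:*
$$\sum_{s\le r}\ \sum_{P\in\mathcal D_s,\,P\cap B\ne\emptyset}[Y_t]_P^2\le CKr^2,\tag{2.1}$$
$$n_P\le Cs^2+\ell^{5/4}\qquad(P\in\mathcal D_s,\ s\text{ any scale}),\tag{2.2}$$
$$|x_i(t)-\Psi_{t_0,t}(x_i(t_0))|\le\ell^2(t-t_0)^{1/3}.\tag{2.3}$$
*Moreover, for $p<\infty$, $t\le T$ and $Q\in\mathcal D_r$ with $r\ge\ell$,*
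$$\|[Y_t]_{Q,6}\|_p\le CKr^{1/2},\qquad\|[Y_t-\mathbb EY_t]_{Q,6}\|_p\le CK.\tag{2.4}$$

**Proof.** *Step 0: localized energies.* Let $\ell\le r<L$, and let $Q\in\mathcal D_r$ have center $z$. Define
$$\omega_0(x)=\Big(1+\frac{L^2}{r^2}\sum_{j=1,2}\sin^2\frac{\pi(x-z)^{(j)}}L\Big)^{-1},\qquad\omega_t=\omega_0\circ\Psi_{t,0}.$$
Then $0<\omega\le1$, $|\nabla^j\omega|\le Cr^{-j}\omega$ and $\int\omega^2\le Cr^2$. Write $\omega_i=\omega_t(x_i)$, let $\omega_P$ be the value of $\omega_t$ at the center of $P$, and put $\nu=\omega_tY_t$. Set
$$\mathcal E=\mathcal E_Q(t)=\frac12\sum_{i\ne j}\omega_i\omega_jG_1(x_{ij})+\frac12\iint(G_r-G_1)\,d\nu\,d\nu+\sum_i\omega_i^2+r^2.$$

Since $G_1\ge1$ near $0$, subdividing the unit squares gives $\sum_{P\text{ unit}}\omega_P^2n_P^2\le C\mathcal E$. Also $\omega_P[Y]_P\le C[\nu]_P$ when $P$ has side at most $r$. Lemma 2.1(ii) therefore yields
$$\sum_{s\le r}\sum_{P\in\mathcal D_s}\omega_P^2[Y]_P^2+\sum_{P\text{ unit}}\omega_P^2n_P^2\le C\mathcal E.\tag{2.5}$$
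Lemma 2.1(i) and the Assumptions give $\mathcal E_Q(0)\le CKr^2$. Here a scale $s>\ell$ contributes only $O(K^2r^2/s)$.

Split the drift of $x_i$ as $u(x_i)+F_i+v_r(x_i)$, where
$$F_i=\nabla G_r*\mu(x_i)-\sum_{j\ne i}\nabla G_r(x_{ij}),\qquad v_r=-\nabla(G-G_r)*Y.$$
Let $\mathsf v(t)$ be the maximum of $r^j\sup|\nabla^jv_r|$ over $j\le2$ and $\ell\le r<L$. For a constant $C_*$ to be chosen, let $\tau$ be the first time at which
$$\mathcal E_Q\ge C_*Kr^2\ \text{ for some }r,Q,\qquad\text{or}\qquad\int_0^t(\mathsf v^2+\ell^{-1/2}\mathsf l^2)\,d\sigma\ge1.$$

At any time, every disc of radius $r$ lies in $\{\omega\ge c\}$ for some $Q\in\mathcal D_r$. So up to time $\tau$, (2.1) holds with constant $CC_*$. It follows that (2.2) holds up to time $\tau$ with a constant independent of $C_*$, once $N$ is large. Step 1 uses only (2.2) and (2.5), so its constants do not depend on $C_*$.

*Step 1: the energy inequality.* We estimate the terms of Itô's formula for $\mathcal E$ up to time $\tau$.

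(a) The weight is transported by $u$. Therefore $(\partial_t+\sum_iu(x_i)\cdot\nabla_i)\mathcal E$ equals
$$\frac12\sum_{i\ne j}\omega_i\omega_j(u(x_i)-u(x_j))\cdot\nabla G_1(x_{ij})+\frac12\sum_{s\le r}\iint(u(x)-u(y))\cdot\nabla k_s(x-y)\,d\nu\,d\nu.$$
The first kernel is bounded and has range at most $1$. By Lemma 2.1(i) and (2.5), the whole expression is at most $C\mathcal E$.

(b) Differentiation gives $\nabla_i\mathcal E=-\omega_i^2F_i+\omega_ie_i$, where
$$\begin{aligned}e_i={}&\sum_{j\ne i}(\omega_j-\omega_i)\nabla G_1(x_{ij})+\omega_i\nabla G_1*\mu(x_i)+\int(\omega(y)-\omega_i)\nabla(G_r-G_1)(x_i-y)\,dY(y)\\&+\frac{\nabla\omega(x_i)}{\omega_i}\Big(\sum_{j\ne i}\omega_jG_1(x_{ij})+(G_r-G_1)*\nu(x_i)+2\omega_i\Big).\end{aligned}$$
Let $n_i$ be the number of particles within distance $1$ of $x_i$, and let $P_s(i)\in\mathcal D_s$ contain $x_i$. Then
$$|e_i|\le C\omega_i\Big(1+\frac{n_i\mathsf l}r+\frac1r\sum_{s\le r}[Y]_{P_s(i)}\Big).$$
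By (2.2) and (2.5), $\sum_i\omega_i^2n_i^2\le C\ell^{5/4}\mathcal E$ and $\sum_i\omega_i^2[Y]_{P_s(i)}^2\le C(s^2+\ell^{5/4})\mathcal E$. Since $\sum_{s\le r}(s+\ell^{5/8})\le Cr$, Minkowski's inequality gives
$$\sum_i|e_i|^2\le C(1+\ell^{-1/2}\mathsf l^2)\,\mathcal E.\tag{2.6}$$

(c) Up to a term independent of the particles, $\mathcal E$ equals
$$\frac12\sum_{i\ne j}\omega_i\omega_jG_r(x_{ij})-\sum_i\omega_i\,(G_r-G_1)*(\omega\mu)(x_i)+\Big(1+\frac\beta4\log r\Big)\sum_i\omega_i^2.$$
The Laplacians of the last two sums are $O(\sum\omega_i^2)$, because $\int G_r\le Cr^2$. The Laplacian of the first term is
$$\sum_{i\ne j}\Big(\omega_i\omega_j\Delta G_r+\big(\omega_j\nabla\omega(x_i)-\omega_i\nabla\omega(x_j)\big)\cdot\nabla G_r+\omega_j\Delta\omega(x_i)\,G_r\Big)(x_{ij}).$$
Each summand is at most $Cr^{-2}\omega_i^2(1+G_r(x_{ij}))\mathbf 1_{|x_{ij}|\le r}$. By (2.2), $\sum_j\big(\mathbf 1_{|x_{ij}|\le r}+(G_r-G_1)(x_{ij})\big)\le Cr^2$. Hence $\sum_i\Delta_i\mathcal E\le C\mathcal E$.

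Put $\mathsf D=\sum_i\omega_i^2|F_i|^2$. By (a), (b), (c) and Young's inequality,
$$d\mathcal E\le\Big(-\tfrac12\mathsf D+C(1+\mathsf v^2+\ell^{-1/2}\mathsf l^2)\mathcal E\Big)dt+dM,\qquad d\langle M\rangle\le\Big(2\mathsf D+2\sum_i|e_i|^2\Big)dt.$$
With probability at least $1-e^{-r^2/4}$, the local martingale $M$ satisfies $M\le\frac18\langle M\rangle+r^2$ at all times. There are $O(N)$ squares. By (2.6) and Gronwall's lemma, on an overwhelming event,
$$\mathcal E_Q(t)+\frac14\int_0^t\mathsf D\,d\sigma\le C_0Kr^2\qquad\text{for all }r,Q\text{ and }t\le\tau\wedge T.\tag{2.7}$$
We now fix $C_*=2C_0$.

*Step 2: linear statistics.* Let $f\in\mathcal T_3(Q)$ with $Q\in\mathcal D_r$, $\ell\le r<L$, and put $f_\sigma=f\circ\Psi_{\sigma,t}$. This function has size $1$ at scale $r$ and is supported in a disc of radius $Cr$. With $\mathcal B_\sigma f=G*\operatorname{div}(\mu_\sigma\nabla f)$, formula (1.4) gives
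$$Y_t(f)=Y_0(f_0)+\int_0^tY_\sigma(\mathcal B_\sigma f_\sigma)\,d\sigma+\mathcal R,\tag{2.8}$$
where $\mathcal R$ collects the Laplacian term, the stress and the martingale.

Up to time $\tau$, the Laplacian term and the bracket of the martingale are $O(1)$ by (2.2). The part of $A(f_\sigma)$ coming from $G_1$ is at most $Cr^{-2}\sum(n_P+1)^2$, the sum being over the unit squares near the support. By Lemma 2.1(i), the part coming from $k_s$, $s\le r$, is at most $Cr^{-2}\sum[Y]_P^2$, the sum being over the nearby $P\in\mathcal D_s$. By (2.1) these parts add up to $O(K)$. The rest is $-Y(\nabla f_\sigma\cdot v_r)=O(K^{1/2}\mathsf v)$. Thus $\|\mathbf 1_{t\le\tau}\mathcal R\|_p\le CK$.

Next, $\Delta G=-\pi\beta\delta_0+\vartheta$, where $\vartheta$ has size $L^{-2}$ at scale $L$. Hence
$$\mathcal Bf=-\pi\beta\mu f+\vartheta*(\mu f)-\operatorname{div}\big(G_r*(f\nabla\mu)\big)-\sum_{s>r}\operatorname{div}\big(k_s*(f\nabla\mu)\big).\tag{2.9}$$
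Since $\int|\nabla G_r|\le Cr$, this is a sum over $s\ge r$ of $C^3$ functions of size $r/s$ at scale $s$, supported in discs of radius $Cs$. A function at scale $L$ splits into boundedly many at scale $L/2$.

Let $y(t)$ be the supremum of $r^{-1/2}\|\mathbf 1_{t\le\tau}Y_t(f)\|_p$ over all $r,Q,f$ as above. Since $\sum_{s\ge r}(r/s)s^{1/2}\le Cr^{1/2}$, (2.8) gives $y(t)\le CK+C\int_0^ty$. So $y\le CK$.

We have $\mathsf v\le C\sum_{s>\ell}s^{-1}\max_{P\in\mathcal D_s}[Y]_{P,6}$. By Lemma 2.1(iii), $\|\mathbf 1_{t\le\tau}\mathsf v(t)\|_p\le CKN^{1/p}\ell^{-1/2}$ for every $p$. Hence the event $\int_0^{\tau\wedge T}\mathsf v^2\le1/4$ is overwhelming. Together with Lemma 2.2 and (2.7), this shows that $\{\tau>T\}$ is overwhelming, which proves (2.1) and (2.2).

All terms of (2.8) have moments bounded polynomially in $N$, so the indicators can now be removed. This gives the first half of (2.4). For the second half, subtract expectations in (2.8). The deterministic term $Y_0(f_0)$ disappears, and the same Gronwall argument applies without the factor $r^{-1/2}$.

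*Step 3: displacements.* On an overwhelming event, all the $W^i$ have $C^{1/3}$ seminorm at most $\ell$. Let $\xi(t)$ be the left side of (2.3). Use (2.7) for the square of $\mathcal D_\ell$ containing $\Psi_{t_0,0}(x_i(t_0))$. As long as $\xi\le\ell$ we have $\omega_i\ge c$, so $\int_{t_0}^t|F_i|^2\le CK\ell^2$. Gronwall's lemma then gives $\xi(t)\le CK^{1/2}\ell(t-t_0)^{1/3}$. This bound therefore holds for $t-t_0\le cK^{-3/2}$. Chaining $O(K^{3/2})$ such intervals gives $\xi(t)\le CK^2\ell(t-t_0)^{1/3}$, and (2.3) follows. $\square$

## 3. Self-averaging of the stress

### 3.1 Removing the singularity

Put $\eta=\ell^{-2}$. The *input* of particle $i$ is the $\mathbb R^2$-valued process
$$U_i(t)=x_i(t)-x_i(0)+\int_0^t\sum_{j\ne i}\nabla G_\eta(x_{ij})\,d\sigma.$$
It satisfies $dU_i=b_i\,dt+dW^i$, where
$$b_i=u(x_i)+\nabla G_\eta*\mu(x_i)-\nabla(G-G_\eta)*Y(x_i)=O(N^C).$$

For a subset $\Lambda$ of the torus, we write $i\in\Lambda$ when $x_i(0)\in\Lambda$. Let $\mathcal F^\Lambda_t$ be generated by the inputs $U_i$, $i\in\Lambda$, up to time $t$. Let $w$ be the scale with $\ell^{15}\le w<2\ell^{15}$.

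**Lemma 3.1.** *There is an overwhelming event $\Omega$ on which (2.1)–(2.3) hold, such that each $x_i(t)$ coincides on $\Omega$ with an $\mathcal F_t^{B(x_i(0),w)}$-measurable variable.*

**Proof.** By inner regularity, there is a compact set $\Omega$ of collision-free paths satisfying (2.1)–(2.3) which is overwhelming. On $\Omega$ the inputs are continuous functions of the path. A continuous function on a compact set which is constant on the fibres of a continuous map factors continuously through that map.

It thus suffices to take $x,x'\in\Omega$ whose inputs agree on $[0,t]$ for all $j\in B(x_i(0),w)$, and to prove that $x_i(t)=x_i'(t)$.

Cut $[0,t]$ into $O(\ell^{12})$ steps of length at most $\ell^{-12}$. Suppose that, at the start $t_0$ of a step, $x_j=x_j'$ for all $j\in B(x_i(0),\varrho)$, where $\varrho\le w$. Call two labels *neighbours* if the particles come within distance $\eta$ during the step, along $x$ or along $x'$. By (2.3), they are then within $C\ell^{-2}$ at time $t_0$ along that path. Also by (2.3), particles within distance $2$ at time $t_0$ started within distance $C_1\ell^2$.

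Let $j\in B(x_i(0),\varrho-C_1\ell^2)$, and follow a chain of distinct neighbours from $j$. As long as the positions at time $t_0$ remain in $B(x_j(t_0),1)$, the next label lies in $B(x_i(0),\varrho)$, so it has the same position on both paths. The chain cannot leave this unit disc: that would take $c\ell^2$ particles, and by (2.2) the disc holds only $O(\ell^{5/4})$.

During the step, the connected component of $j$ therefore solves the same closed system of ordinary differential equations on both paths, with the same initial data and inputs. The coefficients are locally Lipschitz away from collisions, so the two solutions agree. Each step reduces $\varrho$ by $C_1\ell^2$, and the total loss is $O(\ell^{14})<w$. $\square$

### 3.2 A hierarchy of filtering inequalities

Let $Z$ be a function of the Brownian paths on $[0,T]$, with $|Z|\le1$ and $\mathbb EZ=0$. Write $Z=\sum_i\int_0^T\gamma_i\cdot dW^i$, so that $\sum_i\mathbb E\int_0^T|\gamma_i|^2dt\le1$. Define
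$$I(\Lambda,t)=\mathbb E\big[\mathbb E[Z\mid\mathcal F^\Lambda_t]^2\big].$$
This is nondecreasing in both arguments and vanishes at $t=0$. Put $m=\exp\sqrt{\log\log N}$. For every $p$ we have $K^p=o(m)$ and $m^p=o(\log N)$.

**Proposition 3.2.** *Uniformly in $Z$,* $\ L^{-2}\int I\big(B(z,N^{1/3}),T\big)\,dz\le C/m$.

We use the filtering equation of Fujisaki, Kallianpur and Kunita [FKK]. It applies because $b$ is bounded and adapted, and states that
$$\mathbb E[Z\mid\mathcal F_t^\Lambda]=\sum_{i\in\Lambda}\int_0^t\Big(\mathbb E[\gamma_i\mid\mathcal F_\sigma^\Lambda]+\operatorname{Cov}(Z,b_i\mid\mathcal F_\sigma^\Lambda)\Big)\cdot d\widetilde W^i_\sigma,\tag{3.1}$$
where the innovations $\widetilde W^i=U_i-\int\mathbb E[b_i\mid\mathcal F^\Lambda_\sigma]\,d\sigma$ are independent $\mathcal F^\Lambda$-Brownian motions.

We also need an elementary bound. Let $\Lambda'\supset\Lambda$, and let $X$ be an $\mathcal F_t^{\Lambda'}$-measurable random vector with $|X|^2\le M$. Then
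$$\mathbb E\big|\operatorname{Cov}(Z,X\mid\mathcal F_t^\Lambda)\big|^2\le M\big(I(\Lambda',t)-I(\Lambda,t)\big).\tag{3.2}$$
Indeed, the covariance is the conditional expectation of $(\mathbb E[Z\mid\mathcal F_t^{\Lambda'}]-\mathbb E[Z\mid\mathcal F_t^\Lambda])X$.

Fix $z$, and let $B_R$ be the union of the squares of $\mathcal D_w$ which meet $B(z,R)$. For $Q\in\mathcal D_r$, let $Q^+$ be the union of the squares of $\mathcal D_r$ within distance $C_2r$ of $Q$, where $C_2$ is a large constant. In the next two lemmas,
$$N^{1/3}\le R\le N^{2/5},\qquad c_r=m^3(R/r)^{1/2}.$$

**Lemma 3.3.** *Let $\Lambda\subset B_{2R}$ be a union of squares of $\mathcal D_w$. For almost every $t$,*
$$\partial_tI(\Lambda,t)\le3\sum_{i\in\Lambda}\mathbb E|\gamma_i(t)|^2+\frac1m+\sum_{w\le r\le mR}c_r\sum_{Q\in\mathcal D_r,\ Q\cap\Lambda\ne\emptyset}\big(I(\Lambda\cup Q^+,t)-I(\Lambda,t)\big).$$

**Proof.** Write $b_i=u_t(\Psi_{0,t}x_i(0))+\sum_{r\ge w}b_i^r$, where
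$$b_i^r=-\nabla k_r*(Y_t-\mathbb EY_t)(x_i)\quad\text{for }r>w,$$
$$b_i^w=u_t(x_i)-u_t(\Psi_{0,t}x_i(0))+\big(\nabla G_\eta*\mu-\nabla(G_w-G_\eta)*Y_t-\nabla(G-G_w)*\mathbb EY_t\big)(x_i).$$
The first term of $b_i$ is deterministic and does not contribute to covariances. All terms are polynomially bounded, so the complement of $\Omega$ contributes errors smaller than any power of $1/N$.

For $Q\in\mathcal D_r$, consider the vector $b^Q=(b_i^r)_{i\in Q}$. It has $O(r^2)$ components. By (2.3), on $\Omega$ it is a function of the positions of the particles which started within $Cr$ of $Q$. By Lemma 3.1, it coincides on $\Omega$ with an $\mathcal F_t^{Q^+}$-measurable vector $\hat b^Q$.

Let $r>w$. On $\Omega$, the point $x_i(t)$ lies in one of boundedly many deterministic squares of $\mathcal D_r$. So (2.4) gives
$$\|b_i^r\|_p\le CK/r,\qquad\|b^Q\|_p\le CK.\tag{3.3}$$
For $r=w$, (2.2)–(2.4) give $|b_i^w|\le Cw^2/\eta\le w^3$ on $\Omega$, and hence $|b^Q|^2\le Cw^8$.

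For $w\le r\le mR$, put $\theta_r=mR/r\ge1$ and $M_r=m^2\theta_r^{1/4}$. Let $\tilde b^Q=\hat b^Q\,\mathbf 1\{|\hat b^Q|^2\le M_r\}$. Since $M_w\ge(N^{1/3}/w)^{1/4}\gg w^8$, nothing is truncated on $\Omega$ when $r=w$. For $r>w$, use (3.3) with $p=34$. In both cases
$$\mathbb E|b^Q-\tilde b^Q|^2\le CK^{34}M_r^{-16}\le m^{-2}\theta_r^{-4}.$$

Only $O(\theta_r^2)$ squares of $\mathcal D_r$ meet $\Lambda$. So the truncations change the vector $(b_i)_{i\in\Lambda}$ by at most $C\sum_rm^{-1}\theta_r^{-1}\le C/m$ in $L^2(\mathbb P)$. By (3.3), discarding the scales $r>mR$ changes it by at most $C\sum_{r>mR}KR/r\le CK/m$. The square of the total error is $o(1/m)$.

For the remaining terms, use $|\sum_rX_r|^2\le C\sum_r\theta_r^{1/4}|X_r|^2$. At a given scale, different squares carry disjoint sets of labels. Apply (3.2) to each $\tilde b^Q$ with $\Lambda'=\Lambda\cup Q^+$. The resulting coefficient is $C\theta_r^{1/4}M_r\le c_r/3$. The lemma follows from (3.1) and Itô's isometry. $\square$

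### 3.3 The associated growth process

The last term in Lemma 3.3 is the generator of a finite Markov chain $\Lambda_\sigma$. Each square $Q$ of side $r\in[w,mR]$ carries an independent Poisson clock of rate $c_r$. When this clock rings and $Q$ meets the current set, $Q^+$ is added to the set. Start from $\Lambda_0=B_R$, and let $\zeta$ be the first time at which $\Lambda_\sigma\not\subset B_{2R}$.

**Lemma 3.4.** *We have $\Lambda_\zeta\subset B_{m^2R}$ and $\mathbb P(\zeta\le m^{-5})\le1/2$.*

**Proof.** The inclusion holds because each $Q^+$ has diameter $O(mR)$.

Suppose that $\zeta\le m^{-5}$. Tracing back from the exit gives squares $Q_1,\dots,Q_j$ which meet $B_{2R}$ and ring in this order by time $m^{-5}$. Here $Q_1$ meets $B_R$, each $Q_{i+1}$ meets $Q_i^+$, and $Q_j^+\not\subset B_{2R}$. Their sides therefore add up to at least $c_0R$, for a constant $c_0\in(0,1)$.

Only $O(\log m)$ squares of side larger than $c_0R$ meet $B_{2R}$, and their rates are $O(m^3)$. With probability $1-o(1)$, none of them rings by time $m^{-5}$. In that case, cut the chain when the sum of the sides first reaches $c_0R$. The sum is then at most $2c_0R$.

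Since $\sum_{r\le R}(r/R)^{1/10}\le C$, some scale $r=R/\theta$ with $\theta\ge1$ occurs at least $n=\lceil c\theta^{9/10}\rceil$ times in the chain. We obtain $n$ squares of $\mathcal D_r$ which ring in order, the first of which meets $B_{2R}$, and whose successive distances add up to $O(R)$. The number of such sequences is at most
$$C\theta^2\,4^n\binom{\lceil C\theta\rceil+2n}{2n}\le C\theta^2(C\theta^{1/5})^n.$$
A given sequence, with repetitions allowed, rings in order by time $m^{-5}$ with probability at most $(c_rm^{-5})^n/n!\le(Cm^{-2}\theta^{-2/5})^n$. The product of the two bounds is at most $C\theta^2(Cm^{-2})^n$, whose sum over scales is $o(1)$. $\square$

**Proof of Proposition 3.2.** Let $n=\lceil m^6\rceil$ and $R_j=m^{2j}N^{1/3}$, so that $R_n=N^{1/3+o(1)}$. Put $\Sigma(z)=\sum_{i\in B_{R_n}}\mathbb E\int_0^T|\gamma_i|^2dt$.

For $j<n$, take $R=R_j$ and apply Dynkin's formula to $I(\Lambda_\sigma,t-\sigma)$ up to time $\zeta\wedge t$. Lemmas 3.3 and 3.4 give
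$$I(B_{R_j},t)\le\mathbb E\big[I(B_{R_{j+1}},t-\zeta)\mathbf 1_{\zeta<t}\big]+\frac{\mathbb E[\zeta\wedge t]}m+3\Sigma(z).$$
Hence $d_j=\sup_{t\le T}e^{-t}\big(I(B_{R_j},t)-t/m\big)_+$ satisfies
$$d_j\le\mathbb E[e^{-\zeta}]\,d_{j+1}+3\Sigma(z)\le(1-m^{-5}/4)\,d_{j+1}+3\Sigma(z).$$
Since $d_n\le1$, we get $d_0\le e^{-m/4}+3n\Sigma(z)$. The average of $\Sigma(z)$ over $z$ is at most $CR_n^2/L^2=N^{-1/3+o(1)}$. $\square$

### 3.4 Concentration of the stress

**Theorem 3.5.** *For every $p<\infty$, uniformly over $t\le T$ and macroscopic test functions with $\|f\|_{C^8(\mathbb T)}\le1$,*
$$\|A_t(f)\|_p\le CK,\qquad\|A_t(f)-\mathbb EA_t(f)\|_p\longrightarrow0.$$

**Proof.** By Lemma 2.1(i) and (2.4), the contribution of the $k_r$ with $r>\ell$ has $L^p$ norm at most $CL^{-2}\sum_{r>\ell}(L/r)^2K^2r\le CK^2/\ell$.

Let $X$ be the contribution of $G_\ell$. A partition of unity at scale $\ell$ splits it as $X=\sum_{Q\in\mathcal D_\ell}X_Q$. As in Step 2 above, (2.1) gives $|X_Q|\le CK\ell^2/L^2$ on $\Omega$.

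Let $z\in\Psi_{t,0}(Q)$. By (2.3) and Lemma 3.1, $X_Q$ coincides on $\Omega$ with an $\mathcal F_T^{B(z,N^{1/3})}$-measurable variable obeying the same bound. So for every $Z$ as in §3.2,
$$|\mathbb E[ZX_Q]|\le CK\frac{\ell^2}{L^2}\,I\big(B(z,N^{1/3}),T\big)^{1/2}+N^{-10}.$$
The sets $\Psi_{t,0}(Q)$ partition the torus and have area at least $c\ell^2$. Average over $z$ in each of them and sum over $Q$. Proposition 3.2 gives $|\mathbb E[ZX]|\le CKm^{-1/2}$.

Take for $Z$ one half of the centered version of $\operatorname{sgn}(X-\mathbb EX)$. Then $\mathbb E|X-\mathbb EX|\le CKm^{-1/2}$. Since $|X|\le CK$ on $\Omega$, it follows that $\mathbb E|X-\mathbb EX|^p\le CK^pm^{-1/2}\to0$. $\square$

## 4. Kernel of the fluctuation process

### 4.1 Convergence

**Proof of Theorem 1.1.** Apply (1.4) with $f_\sigma=S_{\sigma,t}f$. The Laplacian term is bounded, so the estimate on the mean follows from Theorem 3.5. By (2.4), the random part $Y_\sigma(\Delta f_\sigma)/2N$ of this term tends to $0$ in every $L^p$. With $\widehat Y=Y-\mathbb EY$, Theorem 3.5 gives
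$$\widehat Y_t(f)=\frac1{\sqrt N}\sum_i\int_0^t\nabla f_\sigma(\lambda^i_\sigma)\cdot dW^i_\sigma+o(1)\|f\|_{C^8}\quad\text{in every }L^p.\tag{4.1}$$
The joint brackets of these martingales are bounded. By (2.4) they converge in probability to the deterministic limits (1.5). The martingale central limit theorem gives the finite-dimensional convergence, and the moments converge because the brackets are bounded.

By (4.1), $\|\widehat Y_t(f)\|_4\le C\|f\|_{C^8}$. Applying (1.4) to a fixed $f$ then gives
$$\|\widehat Y_t(f)-\widehat Y_{t'}(f)\|_4\le C\|f\|_{C^9}|t-t'|^{1/2}.$$
Summing over Fourier modes, $\mathbb E\|\widehat Y_t-\widehat Y_{t'}\|_{H^{-11}}^4\le C|t-t'|^2$. Kolmogorov's criterion gives tightness in $C([0,T],H^{-12})$. $\square$

**Proof of Corollary 1.2.** The planar system is globally defined: $\sum_i|\lambda^i|^2$ is a Lyapunov function, and collisions are excluded as in Lemma 2.2. Enlarge the initial disc so that it contains $\operatorname{supp}\rho_0$. Up to time $T$, the mean-field trajectories issued from it stay in some disc $B(0,\varrho)$.

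Take for $a$ a large power of $2$. Choose a periodic kernel and potential as in §1.1 which agree with $g$ and $V$ on $B(0,4\varrho)$. The data are admissible on this torus, with $CK$ in place of $K$. The two mean-field solutions coincide, and so do the two expressions (1.5).

By (2.3), on an overwhelming event the periodic particles stay in $B(0,2\varrho)$. On this event the two particle systems coincide. Off it, linear statistics are $O(N)$, so Theorem 1.1 applies. $\square$

### 4.2 The covariance kernel

**Theorem 4.1.** *Let $g$ be the Green function.*

*(i) (short distances) Let $\varphi,\varphi'\in C_c^\infty(\mathbb R^2)$ and $\lambda\in\mathbb T$, and put $\varphi_\varepsilon=\varphi((\cdot-\lambda)/\varepsilon)$. Then*
$$\lim_{\varepsilon\to0}\operatorname{Cov}\big(Y_t^\infty(\varphi_\varepsilon),Y_t^\infty(\varphi'_\varepsilon)\big)=\rho_t(\lambda)\int_{\mathbb R^2}\nabla\varphi\cdot\mathsf B_t(\lambda)\nabla\varphi',$$
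*where the matrix field $\mathsf B$ solves the upper-convected Maxwell equation*
$$(\partial_t+u\cdot\nabla)\mathsf B=(Du)\mathsf B+\mathsf B(Du)^{\mathsf T}-2\pi\beta\rho\,\mathsf B+\mathrm{Id},\qquad\mathsf B_0=0.\tag{4.2}$$
*Unless $u_0\equiv0$, there is a point at which $\mathsf B_t$ is non-scalar for all small $t>0$.*

*(ii) (stationary case) Suppose that $u_0\equiv0$, so that $\rho_t=\rho_0$. Let $\mathcal K=-\mathcal L_0$, acting on functions modulo constants. Then*
$$\operatorname{Cov}\big(Y_t^\infty(f),Y_{t'}^\infty(f')\big)=\frac1{2\pi\beta}\int\nabla f\cdot\nabla\big(e^{-|t-t'|\mathcal K}-e^{-(t+t')\mathcal K}\big)f'.$$

**Proof.** (i) Modulo constants, $f_\sigma=S_{\sigma,t}\varphi_\varepsilon$ solves
$$(\partial_\sigma+u\cdot\nabla-\pi\beta\rho)f=\tfrac\beta2\operatorname{div}\big(g*(f\nabla\rho)\big).$$
The right side is a bounded operator from $L^2$ to $H^1$, and $\|\varphi_\varepsilon\|_{L^2}=O(\varepsilon)$. By Duhamel's formula, $f_\sigma$ is within $O(\varepsilon)$ in $H^1$ of
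$$E_{\sigma,t}\cdot(\varphi_\varepsilon\circ\Psi_{\sigma,t}),\qquad E_{\sigma,t}=\exp\Big(-\pi\beta\int_\sigma^t\rho_{\sigma'}\circ\Psi_{\sigma,\sigma'}\,d\sigma'\Big).$$
Insert this in (1.5), and use that $\Psi_{\sigma,t}$ pushes $\rho_\sigma$ to $\rho_t$. The limit has the stated form, with
$$\mathsf B_t=\int_0^t\big(E_{\sigma,t}^2\,D\Psi_{\sigma,t}\,D\Psi_{\sigma,t}^{\mathsf T}\big)\circ\Psi_{t,\sigma}\,d\sigma.$$
Differentiating along the flow gives (4.2).

Since $Du_0$ is symmetric, $\mathsf B_t=t\,\mathrm{Id}+t^2(Du_0-\pi\beta\rho_0\mathrm{Id})+O(t^3)$. If $Du_0$ is scalar everywhere, then $u_0$ is holomorphic on $\mathbb T$, hence constant. Being a gradient, it vanishes.

(ii) We have $\int\nabla\mathcal Kf\cdot\nabla f'=\pi\beta\int\rho_0\nabla f\cdot\nabla f'$. So $\mathcal K$ is bounded and self-adjoint for the Dirichlet product, and $S_{\sigma,t}=e^{-(t-\sigma)\mathcal K}$. Integrate (1.5) in $\sigma$. $\square$

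**Remark.** If $\rho_0>0$, the variance in (ii) tends to $\frac1{2\pi\beta}\int|\nabla f|^2$ as $t\to\infty$. This is the bulk variance found in [LS, BBNY].

### 4.3 An example: the mean is not macroscopic

**Proposition 4.2.** *Let $a=1$, $V=0$ and $\rho_t\equiv1$. Let $g$ be the Green function, let $N$ range over perfect squares, and put $f(\lambda)=\cos4\pi\lambda^{(2)}$. There are $c,t_0>0$ with the following property. For every large $\alpha$, there are admissible data with bounded $K$ such that $Y^N_0\to0$ as distributions and*
$$\limsup_N\mathbb EY^N_t(f)\le-c\alpha^2t\qquad(t\le t_0).$$

For each $\alpha$ the mean is bounded in $N$, by Theorem 1.1. It therefore cannot be a function of $\rho$ and $\lim Y_0^N$.

**Proof.** In this proof constants do not depend on $\alpha$. Choose $\xi\in\frac{2\pi}L\mathbb Z$ with $\xi\to\alpha^{-2}$, and set
$$d(x)=\big(\alpha\cos(2\pi x^{(2)}/L)\sin(\xi x^{(1)}),\,0\big),\qquad\nu=-\operatorname{div}d.$$
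Start the particles at the points $n+d(n)$, $n\in\mathbb Z^2/L\mathbb Z^2$. They are at least $1/2$ apart.

Let $\varphi\in\mathcal T_2(P)$ with $P\in\mathcal D_r$. Taylor's formula at $n$ and summation by parts in $n^{(1)}$ give $|Y_0(\varphi)|\le C\alpha^3$; for $r\le\alpha$ this is trivial. So the data are admissible. Likewise $|\nu(\varphi)|\le C\alpha^3$. For a smooth macroscopic $\varphi$, the same expansion gives $Y_0(\varphi)\to\frac{\alpha^2}4\int\cos^2(2\pi\lambda^{(2)})\,\partial_1^2\varphi=0$.

The midpoint rule for $\varphi(x+d(x))$ has error $O(1+r/\alpha^3)$. The image of Lebesgue measure under $x\mapsto x+d(x)$ has density $1+\nu+O(\alpha^{-2})$. Together with Taylor's formula, this gives
$$\int\big(\varphi(x+d)-\varphi-d\cdot\nabla\varphi\big)=O\big(\min(r^2/\alpha^2,\alpha^2)\big).$$
Combining these bounds, $[Y_0-\nu]_P\le C\big(r^{1/2}+\min(r^2/\alpha^2,\alpha^2)\big)$.

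For measures of zero mass, put $\|\nu'\|_*^2=\iint(G-G_1)\,d\nu'd\nu'$. Its multiplier $\int_1^\infty s\,\hat k(s\,\cdot)\,ds$ dominates that of $G_L-G_1$. Lemma 2.1(i) gives $\|Y_0-\nu\|_*^2\le CN$. Since $\nu$ is an eigenfunction of the Laplacian, we also have $\|\nu\|_*^2\le C\alpha^2N$ and $|\nabla(G-G_1)*\nu|\le C\alpha$.

Let $H$ be as in Lemma 2.2. Up to a constant, $2H=\sum_{i\ne j}G_1(x_{ij})+\|Y\|_*^2$. Itô's formula gives
$$\mathbb EH(t)+\mathbb E\int_0^t|\nabla H|^2\le H(0)+CNt.$$
Hence $\mathbb E\sum_i|x_i(t)-x_i(0)|^2\le C\alpha^2Nt$ for $t\le1$. Now use the identity
$$\|Y_t-\nu\|_*^2=\|Y_t\|_*^2-\|Y_0\|_*^2+\|Y_0-\nu\|_*^2-2(Y_t-Y_0)\big((G-G_1)*\nu\big).$$
It yields $\mathbb E\big[\sum_{i\ne j}G_1(x_{ij})+\|Y_t-\nu\|_*^2\big]\le C(1+\alpha^2\sqrt t)N$.

By Lemma 2.1(i) and (ii), replacing $Y_t$ by $\nu$ changes $\mathbb EA_t(f)$ by at most $C(\alpha+\alpha^2t^{1/4})$. The stress of $\nu$ is
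$$\int\nu\,\nabla f\cdot\nabla G*\nu=-\frac{\pi\beta}{2(\xi^2+4\pi^2/L^2)}\int\nu^2\Delta f\longrightarrow\pi^3\beta\alpha^2.$$
Finally $S_{\sigma,t}f=e^{-\pi\beta(t-\sigma)}f$, so (1.4) gives $\mathbb EY_t(f)=-\int_0^te^{-\pi\beta(t-\sigma)}\mathbb EA_\sigma(f)\,d\sigma+o(1)$. The claim follows. $\square$

## 5. Appendix. Admissible initial conditions

Here $g$ is the Green function and $\mu=\mu_0$. Put
$$H_\mu=\sum_{i<j}G(x_{ij})-\sum_iG*\mu(x_i).$$
The probability measure proportional to $e^{-2H_\mu}$ is the gas (1.2) with potential $-\frac\beta2g*\rho_0$, whose equilibrium density is $\rho_0$.

**Proposition 5.1.** *Let $\rho_0$ be any smooth probability density. With probability tending to one, a sample of this gas is admissible with $K=C\log\log N$. The minimizers of $H_\mu$ are also admissible, and they lie in $\operatorname{supp}\mu$.*

Minimizers on a large torus thus provide initial data for Corollary 1.2. Step 1 below adapts the Lagrange interpolation argument of [Am], and Step 2 uses the isotropic averaging of [Th].

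**Proof.** *Step 1: $[Y]_P\le C\log N$ for all $P$.* Let $h=G*Y$ and $h_j=h-G(\cdot-x_j)$. Given the other points, $x_j$ has density proportional to $e^{-2h_j}$. Therefore
$$\mathbb E\int e^{-2(h_j(y)-h_j(x_j))}\,dy=L^2.$$
With probability $1-O(1/N)$, all $N$ of these integrals are at most $N^3$. Since $\Delta h_j\le C$, the mean of $h_j$ over $B(y,1)$ is at most $h_j(y)+C$. Jensen's inequality then gives
$$h_j(x_j)\le\inf h_j+C\log N.\tag{5.1}$$
For a minimizer, $h_j(x_j)=\inf h_j$. In that case $x_j\in\operatorname{supp}\mu$, because $h_j$ is strictly superharmonic elsewhere.

We have $-\Delta G_s=\pi\beta(\delta_0-q_s)$, where $q_s=s^{-2}q_1(\cdot/s)$ and $q_1(x)=-k'(|x|)/(\pi\beta|x|)$. This is a smooth probability density supported in $B(0,s/4)$. Its Fourier transform is $\frac{|\xi|^2}{\pi\beta}\int_s^\infty s'\hat k(s'\xi)\,ds'\ge0$.

The function $q_1*h$ is subharmonic outside the discs $B(x_j,1/4)$. So it attains its maximum at a point $y$ of one of the closed discs, say the $j$-th. By (5.1) and the mean value inequality, the nonnegative function $h_j-\inf h_j$ has integral $O(\log N)$ over $B(x_j,1)$. Consequently
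$$q_1*h(y)\le\inf h_j+C\log N\le\inf h+C'\log N.$$
It follows that $h-\inf h$ has integral $O(\log N)$ over every unit square. Since $Y(f)=-(\pi\beta)^{-1}\int(h-\inf h)\Delta f$, the claim follows.

This proves Assumption (ii). Fix a scale $s\asymp\log N$. The squares of side larger than $s$ contribute $O(\ell^2)$ to Assumption (i).

*Step 2: small scales.* Let $Q\in\mathcal D_\ell$. By Step 1, at most $n_0=C\ell^2$ particles lie within distance $s$ of $Q^*$. For a set of labels $J$, let $\bar H_J$ be the average of $H_\mu$ when the particles of $J$ receive independent displacements with density $q_s$.

We claim that, with probability tending to one, $H_\mu-\bar H_J\le n_0$ for every $Q$, where $J$ is the set of particles in $Q^*$. For a minimizer this is trivial.

For a fixed $J$, let $E_J$ be the set of configurations for which $J$ is the set of particles in $Q^*$, the bound $n_0$ on the particle number holds, and $H_\mu-\bar H_J>n_0$. By Jensen's inequality and translation invariance of Lebesgue measure,
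$$\int_{E_J}e^{-2H_\mu}\le e^{-2n_0}\int_{E_J'}e^{-2H_\mu}.$$
Here $E_J'$ is the set of configurations with at most $n_0$ particles within distance $s$ of $Q^*$, including all those of $J$. A configuration belongs to at most $2^{n_0}$ of the sets $E_J'$. Summing over $J$ and $Q$ proves the claim.

Put $\iota=\int G_s\asymp s^2$ and $\Gamma=G_s+G_s*q_s$. From $G*q_s=G-G_s+\iota/L^2$ we obtain
$$H_\mu-\bar H_J=\frac12\sum_{i\ne j\in J}\Gamma(x_{ij})+\sum_{i\in J,\,j\notin J}G_s(x_{ij})-\sum_{i\in J}G_s*\mu(x_i)+\frac{\iota|J|}{L^2}.$$
The second and fourth terms are nonnegative, and $G_s*\mu=\iota\mu+O(s^3/L)$.

Let $\nu=\mathbf 1_{Q^*}Y$. At distance more than $s$ inside $Q^*$, we have $\Gamma*(\mathbf 1_{Q^*}\mu)=2\iota\mu+O(s^3/L)$. By Step 1, the remaining boundary layer contains $O(\ell s\log N)$ particles. Smoothing the indicator at unit scale also gives $Y(\mathbf 1_{Q^*}\mu)=O(\ell\log N)$. Therefore
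$$\frac12\iint_{x\ne y}\Gamma\,d\nu\,d\nu=\frac12\sum_{i\ne j\in J}\Gamma(x_{ij})-\iota\sum_{i\in J}\mu(x_i)+o(\ell^2)\le H_\mu-\bar H_J+o(\ell^2).$$

The kernel $G_s*q_s$ is positive definite, and $(\Gamma-G_1)(0)=O(\log s)$. Restoring the diagonal gives
$$\sum_{i\ne j\in J}G_1(x_{ij})+\iint(G_s-G_1)\,d\nu\,d\nu\le C\ell^2\log s.$$
Up to $O(\ell^2)$, the first sum controls both $\sum_{P\text{ unit}}|\nu|(P)^2$ and the logarithmic sum in Assumption (i). Since $[Y]_P=[\nu]_P$ for $P\subset Q$, Lemma 2.1(ii) completes the proof. $\square$
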